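\documentclass[12pt]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[shortlabels]{enumitem}
\setlist{topsep=0ex,itemsep=0ex,parsep=0ex}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\NN}{\mathbb{N}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\begin{document}
\title{\bf The Structure of Bounded-Degree Graphs\\ Excluding an Induced Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a structure theorem for bounded-degree graphs that exclude an arbitrary induced minor: each is a subgraph of a bounded power of a bounded-degree graph whose blocks have bounded Euler genus. This is a counterpart, for non-planar excluded graphs, of Korhonen's induced grid theorem. It implies that these graphs have linear crossing number and, as Hickingbotham conjectured, product structure.

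In fact, such a graph becomes a region intersection graph over a minor-free graph once boundedly many edges are added at each vertex. We show that the added edges cannot be avoided, which disproves a second conjecture of Hickingbotham. The main new tool is an induced minor that is a proper subdivision, is highly connected, and passes close to every vertex.
\end{abstract}

\section{Introduction}

The \defn{induced minors} of a graph are obtained by deleting vertices and contracting edges. For ordinary minors, Robertson and Seymour showed that excluding a planar graph bounds the treewidth, and that excluding any graph forces a tree-like arrangement of pieces that nearly embed in a fixed surface \cite{GM16}. Korhonen \cite{Kor} proved the induced version of the first result for graphs of bounded degree.

An induced version of the second has been missing. It has to allow for crossings everywhere, since a grid with both diagonals in each square excludes an induced minor but has arbitrarily large clique minors \cite{KL}. Hickingbotham \cite{Hick} showed that bounded-degree graphs excluding an induced minor have layerings in which few consecutive layers have small treewidth, and deduced that their asymptotic dimension is at most $2$. Later work on dimension \cite{HIMW,Had} and on separators \cite{DRSW} needs no degree bound. These results show that the graphs share certain properties with minor-free graphs. In this paper we show that, when the degree is bounded, the graphs are built from minor-free graphs by a local operation.

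\subsection{The Structure Theorem}

A \defn{$c$-representation} of a graph $G$ in a \defn{host} graph $W$ assigns to each $v\in V(G)$ a non-empty connected subgraph $R_v$ of $W$, its \defn{region}, so that adjacent vertices have intersecting regions and each region meets at most $c$ regions.

\begin{thm}\label{main}
For every graph $H$ and $\Delta\in\NN$ there exist $g,c\in\NN$ such that every $H$-induced-minor-free graph with maximum degree at most $\Delta$ has a $c$-representation in a graph whose blocks have Euler genus at most $g$.
\end{thm}

The host excludes a fixed complete graph as a minor. Recall that the power $M^p$ joins the vertices of $M$ that are at distance at most $p$.

\begin{cor}\label{power}
For every graph $H$ and $\Delta\in\NN$ there exist $g,p\in\NN$ such that every $H$-induced-minor-free graph $G$ with maximum degree at most $\Delta$ is a subgraph of $M^p$, for a graph $M$ with at most $2|V(G)|$ vertices, maximum degree at most $p$, and blocks of Euler genus at most $g$.
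\end{cor}

\subsection{Product Structure and Crossing Number}

Corollary~\ref{power} transfers results from minor-free graphs to our setting. Here are two examples.

\begin{cor}\label{apps}
For every graph $H$ and $\Delta\in\NN$ there exists $c\in\NN$ such that every $H$-induced-minor-free graph $G$ with maximum degree at most $\Delta$
\begin{enumerate}[(a)]
\item is a subgraph of the strong product of a path and a graph of treewidth at most $c$; and
\item has crossing number at most $c|V(G)|$.
\end{enumerate}
\end{cor}

Part (a) is the first of the two conjectures in \cite{Hick}, and it implies the layering theorem mentioned above.

\subsection{Region Intersection Graphs}

A graph is a \defn{region intersection graph} over $W$ if it is the intersection graph of connected subgraphs of $W$ \cite{Lee}. Lokshtanov and McCarty conjectured that graphs excluding an induced minor are region intersection graphs over graphs excluding a minor. Bonnet and Hickingbotham \cite{BH} found counterexamples of unbounded degree, and the second conjecture in \cite{Hick} is that there are none of bounded degree. Theorem~\ref{main} says that this holds after adding boundedly many edges at each vertex. Without these edges it is false.

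\begin{thm}\label{counter}
For every $t\in\NN$ there is a $K_5^{(9)}$-induced-minor-free graph with maximum degree at most $22$ that is not a region intersection graph over any $K_t$-minor-free graph.
\end{thm}

\section{Preliminaries}

\subsection{Notation}

Graphs are finite. We write $H^{(r)}$ for $H$ with each edge subdivided $r$ times, and $N^r[X]$ for the set of vertices within distance $r$ of $X$. Two sets are \defn{anti-complete} if they are disjoint and no edge joins them. The \defn{adhesion sets} of a tree-decomposition are the intersections of adjacent bags. Genus always means Euler genus, and two vertices of an embedded graph are \defn{cofacial} if they lie on a common face. Throughout, $\Delta\geq3$, $\sigma:=4\Delta+4$ and $h:=\max\{5,|V(H)|\}$.

\subsection{Representations}

\begin{lem}\label{transfer}
Suppose that $G'$ has a $c$-representation in $W$, and that $\pi\colon V(G)\to V(G')$ has fibres of size at most $p$ and maps adjacent vertices to vertices at distance at most $p$. Then $G$ has a $c'$-representation in $W$, where $c'$ depends only on $c$ and $p$.
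\end{lem}

\begin{proof}
Give $v$ the union of the regions of $N^p[\pi(v)]$.
\end{proof}

We can also add a vertex of bounded degree, or an edge, to a represented graph: add one host vertex and join it to the regions concerned. The genus of the host and the value of $c$ increase by a bounded amount.

\subsection{Unbreakability}

A graph is \defn{$(q,k)$-edge-unbreakable} if each edge cut with at most $k$ edges has a side with at most $q$ vertices. Most of the paper is devoted to the following special case of Theorem~\ref{main}.

\begin{prop}\label{core}
For all $H$ and $\Delta$ there exists $k$ such that, for every $q$, there exist $g$ and $c$ with the following property. Every connected $(q,k)$-edge-unbreakable $H$-induced-minor-free graph with maximum degree at most $\Delta$ has a $c$-representation in a graph of genus at most $g$.
\end{prop}

We will argue with a sequence of counterexamples. So in Sections~\ref{SecSkel}, \ref{SecSurf} and~\ref{SecCore}, $G$ denotes a term of a sequence of connected graphs with maximum degree at most $\Delta$ whose orders tend to infinity. All objects are chosen for each term, and finitely many terms may be discarded. A quantity is \defn{bounded} if one upper bound serves for all terms and all choices. A \defn{constant} is fixed before the sequence is; in particular, it does not depend on $q$.

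A graph $S$ is \defn{$\alpha$-unbreakable} if it is connected, its degree is bounded, its order tends to infinity, and for every set $Y$ of at most $\alpha$ vertices some component of $S-Y$ misses only a bounded number of vertices of $S$. This component is the \defn{giant} of $S-Y$. A set or subgraph is \defn{dense} if every vertex is within bounded distance of it. The giant of $S-Y$ is dense and $(\alpha-|Y|)$-unbreakable.

\section{Skeletons}\label{SecSkel}

We first outline the proof of Proposition~\ref{core}. In this section we find an induced minor of $G$ that is a proper subdivision of an unbreakable graph and comes close to every vertex. That graph excludes $K_h$ as a minor, so a dense part of it embeds in a surface (Section~\ref{SecSurf}). What remains of $G$ is a system of short paths. Away from a few holes, these paths follow the faces and cross only nearby paths (Section~\ref{SecCore}). At the holes they form a chord diagram, which can be drawn using a few more handles (Section~\ref{SecChords}).

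\subsection{Skeletons and Links}

A \defn{skeleton} of $G$ is a simple graph $S$ together with an induced minor model $(B_x\colon x\in V(S)\cup E(S))$ of $S^{(1)}$ in $G$. Every minor of a skeleton is a skeleton. Since $K_h^{(1)}$ contains $H$ as an induced minor, the skeletons of an $H$-induced-minor-free graph are $K_h$-minor-free. An \defn{$\alpha$-skeleton} is an $\alpha$-unbreakable skeleton whose branch sets have bounded size and dense union.

For $Z\subseteq V(G)$, let $\tau(Z)$ be the set of $x\in V(S)$ such that $N[Z]$ meets $B_x$, or meets $B_e$ for an edge $e$ at $x$. A \defn{link} is a path $Z$ of $G$ with $\tau(Z)\neq\varnothing$ such that $\tau(\{v\})=\varnothing$ for each internal vertex $v$. Single vertices are allowed. Every link has $|\tau(Z)|\leq\sigma$. A path between two branch sets splits into links, and the $\tau$-sets of consecutive ones intersect.

\begin{lem}\label{identify}
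Given pairwise anti-complete links with pairwise disjoint $\tau$-sets, the graph obtained from $S$ by identifying each of these sets to a vertex is a skeleton.
\end{lem}

\begin{proof}
For each link $Z$, merge $Z$, the sets $B_x$ with $x\in\tau(Z)$, and the sets $B_e$ that meet $N[Z]$ into one branch set. Discard the branch sets of loops and repeated edges.
\end{proof}

\subsection{Thinning Steiner Networks}

We use the sparsification scheme of Korhonen \cite{Kor}, which treats one family of distant balls at a time; see also the induced Menger theorems of \cite{GKL,HNST}. We need to preserve connectivity among an unbounded number of terminals. For this we use the following case of the rounding theorem of Lau, Naor, Salavatipour and Singh.

\begin{thm}[\cite{LNSS}]\label{round}
Let $T$ and $U$ be sets of vertices in a multigraph, and let $K\in\NN$. Suppose that the edges have weights in $[0,1]$ such that every cut separating two vertices of $T$ has weight at least $K$, and the edges at each vertex of $U$ have total weight at most $1$. Then some subgraph has $K$ edge-disjoint paths between any two vertices of $T$, and has degree at most $5$ at each vertex of $U$.
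\end{thm}

A vertex of degree at most $5$ lies on at most two paths of an edge-disjoint family. So expanding such vertices into connected graphs at worst halves the connectivity.

\begin{lem}\label{thin}
For every $a$ there is a constant $k$ such that, if $G$ is $(q,k)$-edge-unbreakable with $q$ bounded, then $G$ has a skeleton $S$ with bounded branch sets, and sets $A_1,\dots,A_{a+1}\subseteq V(S)$, such that:
\begin{enumerate}[(i)]
\item for each $j$, the union of the branch sets of $A_j$ is dense in $G$;
\item each component of $S$ contains some $A_j$; and
\item for each $Y\subseteq V(S)$ with $|Y|\leq a$, some component of $S-Y$ contains some $A_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Define the constants
\begin{gather*}
J:=a+1,\quad b:=5J(\Delta+1),\quad r:=b+1,\quad m:=\Delta^{2r+2},\quad D:=\Delta^{r+2},\\
R:=2rm+b+1,\quad C:=10(R+1)\Delta^{2rm+2},\quad K_i:=(2D)^{m-i}(aC+1),\\
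k_1:=2K_0+\Delta,\quad E:=k_1\Delta^R,\quad k:=2K_0E.
\end{gather*}

\emph{Hubs.} Choose $J$ disjoint dense sets of vertices such that any two chosen vertices are at distance more than $4(q+R+1)$. (Take a sufficiently sparse net, and $J$ well-spaced points on a geodesic from each of its points.) Extend each vertex of the $j$th set to a maximal connected set with at most $q$ vertices and at most $k_1$ leaving edges. Call this a \defn{$j$-hub}. More than $k_1-\Delta$ edges leave each hub, since otherwise we could add a neighbour, and the size would stay at most $q$ by unbreakability. So more than $2K_0$ edges leave every connected set that contains a hub and has at most $q$ vertices.

We construct subgraphs $N_i^j$, for $0\leq i\leq m$, of the multigraph obtained by contracting all hubs. In $N_i^j$, any two $j$-hubs will be joined by $K_i$ edge-disjoint paths. Let $V_i$ be the set of vertices outside the hubs that lie in $N_i^1\cup\dots\cup N_i^J$.

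\emph{The first networks.} Fix $j$. Contract the $j$-hubs, and contract $N^R[X]$ for every other hub $X$. At most $E$ edges leave each such $N^R[X]$. Give these edges weight $1/E$, and all other edges weight $1$. Consider a cut separating two $j$-hubs. If it has more than $k$ edges, then its weight is at least $2K_0$. Otherwise one side has at most $q$ vertices of $G$. The component of this side containing a $j$-hub is left by more than $2K_0$ edges, all of weight $1$.

So Theorem~\ref{round} gives a network of connectivity $2K_0$ with at most five edges at each $N^R[X]$. Extend these edges to $X$ by shortest paths, and call the result $N_0^j$. It has at most $5(R+1)$ edges with an end in $N^R[X]$.

\emph{Thinning.} Colour $V(G)$ with $m$ colours so that vertices within distance $2r+1$ have different colours. In step $i$, for each $v\in V_{i-1}$ of colour $i$, let $Z_v$ be the ball of radius $r$ around $v$ in $G[V_{i-1}]$. These balls are disjoint, and at most $D$ edges leave each. For each $j$, identify each ball to a vertex in $N^j_{i-1}$, and give all edges weight $1/D$. Theorem~\ref{round} gives a subnetwork of connectivity $2K_i$ with at most five edges at each ball.

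At most $5J$ vertices of $Z_v$ are ends of edges of these subnetworks. Connect them one at a time, each by a shortest path in $G[Z_v]$ to the set built so far, and call the resulting set $T_v$. Only the last new vertex of each path has neighbours in the earlier set. Hence $G[T_v]$ has at most $b$ vertices of degree at least $3$. Form $N_i^j$ by expanding each ball used by the $j$th subnetwork to $G[T_v]$. Then $V_i\subseteq V_{i-1}$ and $V_i\cap Z_v\subseteq T_v$.

Each edge of $N_i^j$ lies within distance $2r$ of an end of an edge of $N_{i-1}^j$. Therefore, if $X$ is a hub but not a $j$-hub, then at most $C$ edges of $N_m^j$ have an end in $N^{b+1}[X]$.

\emph{The skeleton.} Let $G'$ be induced by $V_m$ and the hubs. Call a vertex \defn{heavy} if it is in a hub or has degree at least $3$ in $G'$. A \defn{node} is a component of the subgraph induced by the heavy vertices. For $v\in V_m$, the ball of radius $r$ around $v$ in $G[V_m]$ lies in $T_v$. So a connected set of heavy vertices that is anti-complete to the hubs has at most $b$ vertices. Thus each node either has at most $b$ vertices, or contains a hub $X$ and lies in $N^{b+1}[X]$.

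The other vertices of $G'$ have degree at most $2$. Split each path of such vertices that joins two distinct nodes into an odd number of subpaths with at most two vertices. Use these alternately as branch sets of edges and vertices. Together with the nodes this gives a skeleton. Discard repeated edges, and components that contain no hub. Let $A_j$ be the set of nodes containing $j$-hubs. Then (i) and (ii) hold. Given $Y$ as in (iii), choose $j$ with $A_j\cap Y=\varnothing$. At most $aC<K_m$ edges of $N_m^j$ meet the branch sets of $Y$, so $A_j$ lies in one component of $S-Y$.
\end{proof}

\subsection{Adding Random Links}

The skeleton above may contain long paths of degree-$2$ vertices. We tie these to the rest using links.

\begin{lem}\label{skeleton}
For every $\alpha$ there is a constant $k$ such that, if $G$ is $(q,k)$-edge-unbreakable with $q$ bounded, then $G$ has an $\alpha$-skeleton.
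\end{lem}

\begin{proof}
Let $S_0$ be given by Lemma~\ref{thin} with $a:=\sigma\alpha$. Let $\ell$ bound the distances in (i), and consider only links of length at most $\ell$. Two links \defn{clash} if they are not anti-complete or their $\tau$-sets meet. Each link clashes with boundedly many others. Mark each link independently with probability $1/2$, and \defn{select} each marked link that clashes with no other marked link.

Let $L$ be a large bounded number. The implicit factors below do not depend on $L$. Partition $V(S_0)$ into connected \defn{pieces}, each with at least $L$ and $O(L)$ vertices. Two pieces are adjacent if the $\tau$-set of some link meets both, so each piece is adjacent to $O(L)$ others. A set $\mathcal Y$ of pieces is \defn{remote} if it is connected and its union misses some $A_j$. A link \defn{leaves} $\mathcal Y$ if its $\tau$-set meets both this union and its complement.

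Let $\mathcal Y$ be remote. From each of its vertices, follow a short path of $G$ to $A_j$; one of the links on this path leaves $\mathcal Y$. So $\Omega(L|\mathcal Y|)$ links leave $\mathcal Y$, and a positive proportion of them are selected independently, each with probability $\Omega(1)$. By Chernoff's bound, the event that fewer than $|\mathcal Y|$ selected links leave $\mathcal Y$ has probability at most $e^{-2\delta L|\mathcal Y|}$, for some $\delta>0$ independent of $L$.

This event is independent of the family of events for remote sets avoiding a certain set of $O(L|\mathcal Y|)$ pieces. Each piece lies in at most $O(L)^s$ connected sets of $s$ pieces. For large $L$ we have
\[
O(L)\sum_{s\geq1}O(L)^se^{-\delta Ls}\leq1 .
\]
So the Lov\'asz Local Lemma applies with weights $e^{-\delta L|\mathcal Y|}$, and we may assume that none of these events occurs. Let $S$ be the skeleton obtained from the selected links by Lemma~\ref{identify}.

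Let $X\subseteq V(S)$ with $|X|\leq\alpha$. Its preimage $X'$ in $S_0$ has at most $a$ vertices, so some component $C$ of $S-X$ contains the image of some $A_j$. Let $\mathcal Y$ consist of the pieces that meet neither $X'$ nor the preimage of $C$. Every component of $\mathcal Y$ is remote, and no link leaves two of them. So at least $|\mathcal Y|$ selected links leave $\mathcal Y$. The $\tau$-set of each becomes a single vertex outside $X\cup V(C)$. A piece outside $\mathcal Y$ that it meets must therefore meet $X'$. There are $O(aL)$ vertices in such pieces, and the selected $\tau$-sets are disjoint. Hence $|\mathcal Y|$ is bounded, and $C$ misses boundedly many vertices. By (ii), no component of $S$ has bounded order, so $S$ is connected.
\end{proof}

\section{Skeletons on Surfaces}\label{SecSurf}

\subsection{Deleting Shallow Sets}

A set $Z$ of vertices in an embedded graph is \defn{$(b,\rho)$-shallow} if it contains at most $b$ roots such that each vertex of $Z$ is reached from a root in at most $\rho$ steps between cofacial vertices of $Z$. Such a set can be arbitrarily large, but deleting it does little harm.

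\begin{lem}\label{clear}
For all $g,b,\rho,s$ there is a constant $\alpha$ such that the following holds. If $P$ is $\alpha$-unbreakable and cellularly embedded in a surface of genus at most $g$, and $Z$ is $(b,\rho)$-shallow, then $P-Z$ has a dense $s$-unbreakable component, and its other components have bounded order.
\end{lem}

We call this component the \defn{giant} of $P-Z$ as well.

\begin{proof}
We use a tree--cotree argument. Let $K$ be the radial graph, which joins vertices to faces with one edge for each angle. Its dual $M$ has vertex set $E(P)$, and the cuts of $M$ are the even subgraphs of $K$ that are null-homologous over $\mathbb Z_2$. The angles at vertices of $Z$ form a subgraph of $K$. It has a spanning forest $F$ with at most $b$ rooted components, in which each path to a root contains at most $\rho+1$ vertices of $P$. Since $F$ is a forest, $M-F$ is connected. Obtain $M'$ from $M-F$ by contracting all angles at vertices outside $Z$. A vertex of $M'$ is either an edge of $P[Z]$, or the set of edges that meet one component of $P-Z$.

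Adding any $g+b$ edges of $M'$ to $F$ gives cycle rank more than $g$, and so creates a non-empty cut of $M$. Hence $M'$ consists of a spanning tree $T$ and fewer than $g+b$ further edges. Each edge of $T$ defines a cut of $M$ that consists of at most $g+b$ angles outside $F$, together with parts of the paths in $F$ from their ends to the roots. This cut partitions $E(P)$, and at most $2(g+b)(\rho+1)$ vertices of $P$ meet both sides. So one side is bounded. Direct each edge of $T$ away from its bounded side, and let $t$ be a sink.

Each component of $T-t$ gives a bounded connected subgraph of $P$ that touches an edge in $t$. Thus $t$ corresponds to a dense component $P'$ of $P-Z$, and all other components are bounded. Now let $|Y|\leq s$, and apply the same argument to the $(b+s,\rho)$-shallow set $Z\cup Y$. All components of $P'-Y$ but one are bounded, and each has a neighbour in $Y$. So $P'$ is $s$-unbreakable.
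\end{proof}

\subsection{Removing the Vortices}

We use the local form of the Graph Minor Structure Theorem \cite[(3.1)]{GM16}, as stated in \cite[Theorem~1]{DKMW}.

\begin{thm}[\cite{GM16}]\label{gmst}
For every $h$ there exists $a$ such that, if $S$ is $K_h$-minor-free and has a tangle of order at least $a$, then there is a set $A$ of at most $a$ vertices and an edge-disjoint decomposition $S-A=S_0\cup\dots\cup S_n$ with the following properties.
\begin{enumerate}[(i)]
\item The graph $S_0$ is embedded in a surface of genus at most $a$. The graphs $S_1,\dots,S_n$ meet each other only in $S_0$, and are assigned closed discs with disjoint interiors. The disc of $S_i$ meets $S_0$ exactly in $\Omega_i:=V(S_0\cap S_i)$, on its boundary.
\item At most $a$ of these graphs have $|\Omega_i|>3$. They are disjoint and are called \defn{vortices}; the others are \defn{small}. A vortex with boundary vertices $w_1,\dots,w_m$ in order has a path-decomposition $(X_1,\dots,X_m)$ with $w_l\in X_l$ and adhesion sets of size at most $a$.
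\item No small $S_i$, and no bag of a vortex, contains the large side of a separation of the tangle induced on $S-A$.
\end{enumerate}
\end{thm}

\begin{lem}\label{surface}
For every $h$ there exists $g^*$ such that for every $s$ there is a constant $\alpha$ for which the following holds. If $G$ has a $K_h$-minor-free $\alpha$-skeleton $S$, then it has an $s$-skeleton of genus at most $g^*$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{gmst} to the tangle that points to the giants, and let $g^*:=a$. By (iii), the small parts and the bags have bounded order. Since $S$ is connected and has bounded degree, $|V(S_0)|$ tends to infinity.

Extend $S_0$ to an embedded graph $Q$ as follows. For each small $S_i$, add a star with leaves $\Omega_i$ if some component of $S_i-\Omega_i$ has three neighbours in $\Omega_i$. Otherwise add an edge between any two vertices of $\Omega_i$ that are joined in $S_i$ by a path with no internal vertex in $\Omega_i$. Then $Q$ is a minor of $S$ with bounded branch sets. Obtain $Q^*$ by adding a cycle around each vortex disc, with a new vertex between any two consecutive boundary vertices.

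Given $Y\subseteq V(Q^*)$, let $Y^+$ contain $A$ and the vertices of $S_0$ that are in $Y$ or adjacent to a vertex of $Y\setminus V(S_0)$. For each $w_l$ among these, also include the adhesion sets on both sides of $X_l$. Then $|Y^+|\leq a+3(2a+1)|Y|$, and vertices of $S_0$ that are connected in $S-Y^+$ are connected in $Q^*-Y$. So the largest component of $Q^*$ is $s'$-unbreakable, with $s'$ as large as we wish. Make its embedding cellular by capping off faces. The new vertices of the added cycles form an $(a,1)$-shallow set. By Lemma~\ref{clear}, $Q$ has an $s$-unbreakable component $P$. It remains to show that $P$ is dense in $S$.

The vertices of $P$ cut the boundaries of the vortex discs into \defn{gaps}. A \defn{pocket} is a component of the complement of $P$ and the vortex discs. Consider the bipartite multigraph whose vertices are the vortex discs and the pockets, and whose edges are the gaps. It can be drawn in the complement of $P$. A non-empty null-homologous even subgraph would separate the two ends of a gap, which is impossible since $P$ is connected. So its cycle rank is at most $a$. Call a gap \defn{plain} if it is the only gap of its pocket and runs from $w_i$ through $w_{i+1},\dots$ to $w_j$ with $i<j$. All but $O(a)$ gaps are plain.

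To each gap assign the bags of its initial and internal vertices, the components of $Q$ in its pocket, and the components of $S_i-\Omega_i$, for small $S_i$, that attach to these components. The set assigned to a plain gap is separated from $P$ by $O(a)$ vertices, so it is bounded. The same holds for the union of the sets assigned to the other gaps.

Let $S'$ be induced by the vertices outside $P$ that are assigned to plain gaps only. The assigned sets give a path-decomposition of $S'$ with bounded bags and adhesion sets of size at most $a$. All but boundedly many vertices outside $S'$ are within bounded distance of $P$. Since $S$ is connected, it suffices to show that each $v\in V(S')$ is within bounded distance of $S-V(S')$.

Suppose not. Let $q$ bound both the size of a bag and the number of vertices missed by a giant. We find disjoint connected sets $D_1,\dots,D_{a+1}$ of size $q+1$ near $v$, starting with any $D_1\ni v$. Let $I_i$ be the interval of bags meeting $D_i$, and let $Y_i$ be the union of the adhesion sets just outside its ends. The giant of $S-Y_i$ meets $D_i$, so it contains a long path starting in $D_i$. Near $v$, this path meets only bags in $I_i$. Let $D_{i+1}$ consist of $q+1$ consecutive vertices of it that avoid $D_1,\dots,D_i$. The intervals are nested, and $I_{a+1}$ contains two consecutive bags. Their intersection meets all $a+1$ sets $D_i$, a contradiction.
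\end{proof}

\section{Chord Diagrams}\label{SecChords}

This section is independent of $G$. The use of handles, crosscaps and jumps is modelled on the analysis of societies in \cite{GM16,KTW}.

\subsection{Rich Sets of Chords}

Let $\Pi$ be a compact connected surface with boundary. A set of \defn{chords} is a set of disjoint pairs of boundary points, which we regard as edges outside $\Pi$. It is \defn{rich} if there are disjoint trees in $\Pi$, meeting the boundary only in ends of chords, whose contraction turns the chords into a graph with a $K_h$ minor. A boundary component is \defn{active} if some chord has exactly one end on it, or if two chords have alternating ends on it.

\begin{lem}\label{active}
There exists $M=M(h)$ such that every set of chords with at least $M$ active boundary components is rich.
\end{lem}

\begin{proof}
Suppose that many components carry alternating chords. Draw $K_h$ in $\Pi$ with a fixed number of crossings, and mark each crossing and one further point on each edge. After a homeomorphism, we may assume that each marked point is replaced by one of these components, whose chords carry the edges across it. This shows richness.

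Otherwise many components each have a chord with exactly one end on them. A digraph of out-degree at most $1$ is $3$-colourable. So we can choose $\binom h2$ of these components and their chords so that no \emph{other} end lies on a chosen component. Cut along arcs to merge the components that contain the other ends. Split these ends into consecutive groups of sizes $h-1,h-2,\dots,0$, and join the $i$th group by a tree $T_i$ in a thin collar. Finally, for $i<j$, take a chord of the $i$th group and join its remaining end to $T_j$ by an arc. Each such arc starts on a new boundary component, so it does not separate the part of $\Pi$ in which the later arcs are drawn.
\end{proof}

\subsection{Drawing the Chords}

\begin{lem}\label{chords}
There exists $z=z(h)$ such that for every $D$ there exists $c$ with the following property. Consider a set of chords of a disc $\Pi_0$ with a symmetric conflict relation, in which each chord conflicts with at most $D$ others. Suppose that no set of at most $z$ pairwise non-conflicting chords is rich. Then discs can be attached to $\Pi_0$ along at most $c$ disjoint boundary intervals in total, so that all but $c$ chords can be drawn in these discs, each crossing at most $c$ others.
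\end{lem}

\begin{proof}
A \defn{band} is a sequence of chords $a_ib_i$ such that the $a_i$ lie in order in one interval and the $b_i$ lie in order, in either direction, in a disjoint interval. Its \defn{span} is the union of the two minimal such intervals. Given bands with disjoint spans, attach to $\Pi_0$ a strip along each span in which the chords of the band run in parallel. Call the resulting surface $\Pi$.

Choose $g_0$ so that $K_h$ embeds in every surface of genus at least $g_0$. Let $\nu^*:=M(g_0+1)$ and $w_\nu:=5^{\nu^*-\nu}w$, where $w$ is chosen below. A \defn{configuration of level $\nu$} consists of at most $\nu$ bands of $w_\nu$ chords with disjoint spans, and at most $2M$ \defn{witness} chords with ends outside the spans. We require that all its chords are pairwise non-conflicting, and that
\[
M\cdot\operatorname{genus}(\Pi)+(\text{number of components of $\partial\Pi$ active for the witnesses})\geq\nu.
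\]

Suppose that a configuration has $M$ active components, or genus at least $g_0$. In the first case take the trees of Lemma~\ref{active} in $\Pi$. In the second, embed $K_h$ in $\Pi$ so that each edge passes through a strip. After an isotopy, the drawing meets each strip in parallel arcs running along it. There are only finitely many topological types of configuration, so some $w=w(h)$ bounds the number of these arcs. Replacing the arcs by chords of the bands shows that the configuration is rich in $\Pi_0$. Let $z:=\nu^*w_0+2M$. Then every configuration has fewer than $M$ active components, and there is none of level $\nu^*$.

Take a configuration of maximum level $\nu$. We obtain a contradiction whenever, using one more band and keeping a fifth of each band, we increase the genus or gain an active component at the same genus. Set aside the chords of the configuration and those that conflict with them.

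Split a band into five equal consecutive parts $B_1,\dots,B_5$. Replacing it by two of these parts preserves the genus and creates one new boundary component between them. This has two consequences.
\begin{enumerate}[(a)]
\item A remaining chord with an end in the span of $B_3$ has its other end in the span of $B_2\cup B_3\cup B_4$. Otherwise, use the bands $B_2$ and $B_4$, and add this chord as a witness. If its other end lies in the span of a different band, first discard the smaller part of that band.
\item No two non-conflicting chords, each either remaining or in $B_3$, cross in the strip of $B_2\cup B_3\cup B_4$. Otherwise, use the bands $B_1$ and $B_5$, and add these two chords as witnesses.
\end{enumerate}
So a remaining chord with an end in the span of $B_3$ crosses neither the first nor the last chord of $B_3$. It can therefore be drawn in the strip of $B_3$, where it crosses at most $D$ others. Replace each band by its part $B_3$. All other remaining chords now have their ends on $\partial\Pi$.

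By the pigeonhole principle and the Erd\H{o}s--Szekeres theorem, any sufficiently large set of chords between two disjoint intervals contains a band of $w_{\nu+1}$ pairwise non-conflicting chords. We may take its span to avoid the other spans and the ends of the witnesses. A band between different components of $\partial\Pi$ would increase the genus. So only boundedly many chords, in terms of $h$ and $D$, join different components. Set them aside.

Suppose that a chord $e$ alternates with many chords on its component of $\partial\Pi$. These include a band that does not conflict with $e$. Its strip either increases the genus, or splits the component into two components joined by $e$. In the latter case both are active, and the other active components stay active. Either way we have a contradiction. So the strips, together with one disc for each component of $\partial\Pi$, are the required discs.
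\end{proof}

\section{Unbreakable Graphs}\label{SecCore}

In this section we prove Proposition~\ref{core}. We choose $k$ large enough for the lemmas below. If the proposition fails for some $q$, then there is a sequence of graphs satisfying its hypotheses whose $n$th term has no $n$-representation in a graph of genus at most $n$. Their orders tend to infinity. We will represent a subsequence with bounded parameters.

\subsection{Routing}

Let $Q$ be a $\theta$-unbreakable graph embedded in a surface $\Sigma$. We consider closed curves that meet $Q$ only in vertices, at most $\theta$ times, and we write $Y$ for the set of vertices met. The graph $Q$ is \defn{tight} if every such simple curve bounds a disc avoiding the giant of $Q-Y$. The faces of a tight graph are discs. Two faces are \defn{close} if some such curve, not necessarily simple, meets each of them or separates it from the giant of $Q-Y$. A set $X$ of at most $\theta$ vertices is \defn{free} if it meets the giant of $Q-Y'$ whenever $|Y'|<|X|$.

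The giants define a tangle of order $\theta$. In the language of \cite{GM11}, tightness makes this tangle respectful, and faces that are not close are at distance $\theta$. The free sets are the independent sets of a matroid \cite[(12.1)]{GM10}. Note that vertices that are pairwise far enough apart form a free set, since every vertex missed by the giant of $Q-Y'$ is near $Y'$. In these terms, the linkage theorem \cite[(3.2)]{GM12} gives the following.

\begin{thm}[\cite{GM12}]\label{route}
For every surface $\Sigma$ and every $z'$, the following holds if $\theta$ is large enough. Let $Q$ be tight in $\Sigma$, and let $\phi_1,\dots,\phi_m$ be distinct faces, no two of them close. Let $X_i$ be a non-empty free set of vertices on $\phi_i$, with $\sum|X_i|\leq z'$. Obtain $\Pi$ by removing from each $\phi_i$ an open disc whose boundary meets $Q$ in $X_i$. Then for any disjoint trees in $\Pi$ that meet the boundary only in $\bigcup X_i$, there are disjoint trees in $Q$ containing the same subsets of $\bigcup X_i$.
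\end{thm}

Let $M$, $z$ and $g^*$ be as in Lemmas~\ref{active}, \ref{chords} and~\ref{surface}. Fix $\theta\geq4$ that works in Theorem~\ref{route} for $z':=4M+2z$ and all surfaces of genus at most $g^*$. Choose constants $0=\alpha_{-1}<\alpha_0<\dots<\alpha_{g^*}$, each sufficiently large in terms of $H$, $\Delta$ and its predecessor. By Lemmas~\ref{skeleton} and~\ref{surface}, $G$ has an $\alpha_{g^*}$-skeleton of genus at most $g^*$. Let $g$ be least such that, on a subsequence, $G$ has an $\alpha_g$-skeleton $P$ embedded in a fixed surface $\Sigma$ of genus at most $g$.

Call a subgraph of $P$ \defn{robust} if it is dense and $(\alpha_{g-1}+\theta)$-unbreakable. \emph{Every robust subgraph $Q$ is tight.} Indeed, if a curve violates tightness, then cutting along it and capping embeds the giant of $Q-Y$ in a surface of smaller genus. This giant is an $\alpha_{g-1}$-skeleton, so this happens for only finitely many terms. Below we only delete shallow sets with constant parameters. By Lemma~\ref{clear} and the choice of $\alpha_g$, all the resulting giants are robust, with uniform bounds.

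\subsection{Holes}

Let $Z(c,\rho)$ be the set of vertices reachable from $c\in V(P)$ in at most $\rho$ steps between cofacial vertices. The \defn{$\rho$-hole} $\Lambda(c,\rho)$ is the set of vertices outside the giant of $P-Z(c,\rho)$. If $Z(c,\rho)\subseteq Z(c',\rho')$, then $\Lambda(c,\rho)\subseteq\Lambda(c',\rho')$. A $\rho$-hole is \defn{maximal} if no other $\rho$-hole properly contains it.

\begin{lem}\label{holes}
\begin{enumerate}[(a)]
\item A vertex cofacial with a vertex of $\Lambda(c,\rho)$ lies in $\Lambda(c,\rho+1)$.
\item If $\Lambda(c,\rho)$ is maximal, then every $\rho$-hole that meets it lies in $\Lambda(c,3\rho+1)$.
\item Given $b$ holes of radius $\rho_0$, there are $\rho\geq\rho_0$, at most a constant depending on $b,\rho_0,\theta$, and at most $b$ maximal holes $\Lambda_i=\Lambda(c_i,\rho)$ as follows. Each given hole lies in some $\Lambda_i$. If $P^+$ is the giant of $P-\bigcup_iZ(c_i,3\rho+1)$, then the sets $\Lambda(c_i,3\rho+1)$ lie in distinct faces $\psi_i$ of $P^+$, no two of them close.
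\end{enumerate}
\end{lem}

\begin{proof}
(a) A face incident with both the hole and the giant is incident with $Z(c,\rho)$.

(b) Let $Z:=Z(c,\rho)$, and let $Z'$ define the other hole. If some face is incident with both sets, then $Z'\subseteq Z(c,3\rho+1)$. Otherwise the boundaries of the faces at $Z'$ form a connected subgraph avoiding $Z$, so $Z'$ lies in one component of $P-Z$, and vice versa. If either component is not the giant, then one hole contains the other, and maximality applies. If both are giants, then each bounded component of $P-Z$ lies in the giant of $P-Z'$, and the holes are disjoint.

(c) Set $\lambda(\rho):=\theta+b(6\rho+4)$. Enlarge the holes to maximal ones. While some $\lambda(\rho)$-hole meets two of them, merge these two using (b), and enlarge all the holes to maximal holes of the new radius. This stops after fewer than $b$ rounds.

Suppose that $i\neq j$, and that a curve $\gamma$ shows $\psi_i$ and $\psi_j$ to be close. (If $\psi_i=\psi_j$, take a curve inside this face.) Let $Z'$ consist of the vertices on $\gamma$, and those sets $Z(c_l,3\rho+1)$ that lie in a face of $P^+$ met by $\gamma$ and contain a neighbour of $P^+$. Consider the edges of $P$ that enter such a face from its boundary, in cyclic order. The inner ends of consecutive ones are cofacial in $P$, and each boundary vertex is cofacial with one of them. So $Z'$ is connected under cofaciality, and hence $Z'\subseteq Z(c,\lambda(\rho))$ for some $c$.

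The giant of $P-Z(c,\lambda(\rho))$ meets the giant of $P^+-(V(P^+)\cap\gamma)$, by Lemma~\ref{clear}. It avoids the vertices on $\gamma$ and cannot enter a face met by $\gamma$. So it avoids $\psi_i$ and $\psi_j$. Thus $\Lambda(c,\lambda(\rho))$ contains $\Lambda_i$ and $\Lambda_j$, a contradiction.
\end{proof}

If $Q\supseteq P^+$ is robust, then faces of $Q$ inside distinct $\psi_i$ are not close either, since the same curve would work for $P^+$.

\subsection{Defects}

Choose $\pi\colon V(G)\to V(P)$ and a bounded $\ell$ such that each $v$ is within distance $\ell$ of $B_{\pi(v)}$. From now on, links are taken with respect to $P$ and have length at most $2\ell+1$. Let $\beta_0:=(M+1)\theta$ and $\beta:=\sigma\beta_0$. The \defn{frontier} of a set consists of its vertices that have a neighbour outside it.

\begin{lem}\label{blob}
For each link $e$ there is a bounded set $U_e\supseteq\tau(e)$ in $P$, with at most $\beta$ frontier vertices, such that $P-U_e$ is connected, each component $D$ of $P[U_e]$ meets $\tau(e)$, and $D$ has a neighbour in the giant of $P-U_e-Y$ whenever $|Y|\leq\beta_0$.
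\end{lem}

\begin{proof}
Let $q'\geq\sigma$ bound the number of vertices missed by a giant of $P$. Choose $U_e\supseteq\tau(e)$ maximal such that $|U_e|\leq q'$ and each component $D$ meets $\tau(e)$ and has at most $\beta_0|D\cap\tau(e)|$ frontier vertices. Bounded components of $P-U_e$ could be added, so there are none. Suppose that $D$ and $Y$ violate the last condition, where we may assume $Y\cap U_e=\varnothing$. Add all vertices outside $U_e$ that are reachable from $D$ by a path with no internal vertex in $U_e\cup Y$. The new set avoids the giant, so it has at most $q'$ vertices. The frontier of $D$ is replaced by a subset of $Y$. This contradicts maximality.
\end{proof}

Two links \defn{conflict} if their distance in $G$ is at most $\kappa$, where $\kappa$ is bounded but large compared with $\ell$, the sizes of the branch sets and the sets $U_e$, and the uniform bounds for the giants. By Lemma~\ref{identify}, identifying each $U_e$ to a vertex, for any pairwise non-conflicting links $e$, leaves $P$ without a $K_h$ minor. With Theorem~\ref{route}, this gives:

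\begin{itemize}
\item[$(\ast)$] Let $Q$ be robust, and let the faces $\phi_i$ and sets $X_i$ be as in Theorem~\ref{route}. Suppose that, after such identifications outside $Q$, the vertices of $\bigcup X_i$ are paired by disjoint paths with interiors outside $Q$. Then these pairs are not rich in $\Pi$.
\end{itemize}

A \defn{class} of $e$ is the set of vertices of $U_e$ in one face of $P-U_e$. There are at most $\sigma$ classes. As in the proof of Lemma~\ref{holes}(c), the frontier of a class is connected under cofaciality. Hence so is the class, and it lies in a $\beta$-hole. Call $e$ \defn{local} if it has only one class.

A \defn{defect} is either a link that is not local, or a pair of non-conflicting local links $e,f$ such that the boundary of some face of $P$ visits $U_e,U_f,U_e,U_f$ in this order. Its \defn{support} is $U_e$ or $U_e\cup U_f$, respectively. The support of a pair lies in one $2\beta$-hole.

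\begin{lem}\label{defects}
After discarding boundedly many links, the supports of all remaining defects lie in a constant number of holes of constant radius.
\end{lem}

\begin{proof}
Let $\rho_0:=2\beta+\theta+2$. Cover each support by at most $\sigma$ holes of radius $\rho_0$, using just one for a pair. Let $\lambda$ be the bound on the radius in Lemma~\ref{holes}(c) for $4M\sigma$ such holes. Greedily choose defects, with all their links pairwise non-conflicting, and an \defn{anchor} in each support. We require that no $(3\lambda+1)$-hole contains the new anchor and a vertex of an earlier support.

If this process stops before $4M(2\sigma+1)$ steps, discard the chosen links and those that conflict with them. Every vertex in the support of a remaining defect then lies in a $(3\lambda+1)$-hole that meets a chosen support, and Lemma~\ref{holes}(b) gives the result.

So suppose it does not stop. By Lemma~\ref{holes}(b), for each covering hole, at most one anchor lies in a $\lambda$-hole that meets it. We can therefore keep $4M$ defects such that no $\lambda$-hole contains the anchor of one and meets the support of another. Apply Lemma~\ref{holes}(c) to their covering holes. The hole $\Lambda_i$ containing an anchor meets no other support. In each case below we find $M$ active faces, which contradicts $(\ast)$ by Lemma~\ref{active}.

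\emph{Case 1: $M$ supports are not contained in the holes of their anchors.} These defects are single links. For each, take shortest paths to $P^+$ from the anchor and from a vertex of $U_e$ in another hole. The ends of these paths form a chord of $P^+$ with exactly one end on the face of the anchor. Ends on a common face come from different links, so they are far apart and form a free set.

We may now assume that $3M$ supports each lie in their own hole. Delete them to obtain a robust graph $Q\supseteq P^+$. The sets $U_e$ are far apart, so Lemma~\ref{blob} shows that each component $D$ of each deleted $P[U_e]$ has a neighbour in the giant of $Q-Y$ whenever $|Y|\leq\beta_0$. In particular, even after $M\theta$ more vertices are deleted, the neighbours of $D$ have rank at least $4$ in the matroid of free sets.

\emph{Case 2: $M$ of these defects are pairs.} The support of a pair $e,f$ lies in one face of $Q$. For each of the four alternating visits to $U_e$ and $U_f$, choose a neighbour of the component visited, so that these four vertices form a free set. We obtain two chords, through $U_e$ and $U_f$. They can be drawn in the face of $Q$ with exactly one crossing, so their ends alternate.

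\emph{Case 3: $M$ links have two classes in faces of $Q$ that are not close.} One neighbour of each of the two classes gives a chord between these faces.

\emph{Case 4: $M$ links have two classes in close faces $x,y$ of $Q$.} Since the classes have neighbours in the giant of $Q-Y$, a curve showing closeness must meet both faces. Take an arc $\gamma$ from $x$ to $y$ that meets $Q$ in as few vertices $v_1,\dots,v_m$ as possible, so $1\leq m\leq\theta$. By Lemma~\ref{holes}(a), $\gamma$ and the boundary of $x$ lie in the disc $\psi_i$ containing the link's support. The boundary of $x$, taken modulo $2$, separates $x$ from $y$ and meets $\gamma$ only in $v_1$. So it contains a cycle $C$ that $\gamma$ crosses at $v_1$. Since $C\subseteq\psi_i$, it separates $x$ from $y$. Let $u,u'$ be the neighbours of $v_1$ on $C$.

Delete the vertices of all $M$ arcs from $Q$, and let $Q'\supseteq P^+$ be the giant. If $|Y|\leq1$, then the giant of $Q'-Y$ contains neighbours of both classes. So it meets the path $C-v_1$, and hence contains $u$ or $u'$. Thus $\{u,u'\}$ is free in $Q'$. Extend it to a free set of size $4$ by a neighbour of each class. All four vertices lie on the face of $Q'$ containing $x$, $\gamma$ and $y$. We obtain one chord through $U_e$, which can be drawn along $\gamma$, and one through $v_1$. They cross exactly once, so their ends alternate.
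\end{proof}

\subsection{Proof of Proposition~\ref{core}}

Apply Lemma~\ref{holes}(c) to the holes of Lemma~\ref{defects}, obtaining $\rho>\beta$, holes $\Lambda_i$, the graph $P^+$ and faces $\psi_i$. Let $P^-\supseteq P^+$ be the giant of $P-\bigcup_iZ(c_i,\rho)$. The vertices outside $P^-$ form the holes $\Lambda_i$, which lie in distinct faces $\phi_i\subseteq\psi_i$ of $P^-$. All other faces of $P^-$ are faces of $P$.

The graph $P^+$ is dense in $P^-$. Indeed, every vertex of $P^-$ in $Z(c_i,3\rho+1)$ is within $3\rho+2$ cofacial steps in $P^-$ of any fixed vertex on $\phi_i$, so Lemma~\ref{clear} applies to $P^-$.

The \defn{foot} $f(v)$ of $v\in V(P)$ is the first vertex of $P^-$ on a shortest path from $v$. For each remaining link $e$, we form \defn{pairs} of vertices of $U_e$. If $e$ is local, take all cofacial pairs, choosing a common face of $P$ for each. Otherwise take all pairs. In both cases the pairs form a connected graph on $U_e$.

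If the face chosen for a pair is a face of $P^-$, draw the pair as a straight segment in that face, viewed as a convex polygon. Two such segments cross only if their links are equal or conflict, since otherwise we have a defect whose support is not contained in the holes.

Every other pair $uv$ gives a chord $f(u)f(v)$ with ends on the faces $\phi_i$. Its link $e$ has $U_e\cap V(P^+)=\varnothing$. This is clear if $e$ is not local. If $e$ is local, then $U_e$ lies in a $(\beta+1)$-hole that meets some $\Lambda_i$, by Lemma~\ref{holes}(a), so Lemma~\ref{holes}(b) applies. Omit the chords whose feet are within a suitable bounded distance in $P^-$. Remove a small open disc from each $\phi_i$ to obtain a surface $\Sigma^\circ$. Move the ends of the chords to distinct points of its boundary, along non-crossing arcs from their feet. Two chords conflict if their links are equal or conflict.

We claim that no set of at most $z$ pairwise non-conflicting chords is rich in $\Sigma^\circ$. Extend each of their feet to $P^+$ by a shortest path in $P^-$. These paths have bounded length, so they are disjoint and their ends are far apart in $P^+$. Hence the ends on each $\psi_i$ form a free set. Being disjoint, the paths preserve the cyclic order from $\phi_i$ to $\psi_i$. Each chord is realised outside $P^+$ through its set $U_e$. The claim now follows from $(\ast)$.

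Cut $\Sigma^\circ$ along arcs that avoid the chord ends until it has one boundary component. A collar of this component, cut open, is a disc $\Pi_0$ with all chord ends on its boundary. A set that is rich in $\Pi_0$ is rich in $\Sigma^\circ$, so Lemma~\ref{chords} applies. Attach the discs that it provides to $\Sigma^\circ$ along the corresponding boundary intervals. There are boundedly many intervals, so the resulting surface has bounded genus. In it we have drawn $P^-$, the segments, and all but boundedly many chords, with boundedly many crossings on each curve.

Let $\Gamma$ be the graph on $V(P^-)$ formed by these edges, segments and chords. Turn each crossing into a host vertex, and let the region of a vertex be the union of its curves. This represents $\Gamma$ with bounded parameters. Now add the boundedly many undrawn chords to $\Gamma$, and make $f(U_e)$ a clique for each discarded link $e$. The parameters stay bounded, and now $f(\tau(e))$ has bounded diameter in $\Gamma$ for every link $e$.

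If $uv\in E(G)$, then a path of length at most $2\ell+1$ joins $B_{\pi(u)}$ to $B_{\pi(v)}$, and it splits into links. So $f\circ\pi$ maps adjacent vertices of $G$ to vertices at bounded distance in $\Gamma$. Its fibres are bounded. By Lemma~\ref{transfer}, $G$ is represented with bounded parameters, which is the desired contradiction.\qed

\section{Proof of the Structure Theorem}

We use a decomposition theorem of Cygan, Komosa, Lokshtanov, Pilipczuk, Pilipczuk, Saurabh and Wahlstr\"om.

\begin{thm}[\cite{CKL}]\label{lean}
For every $k$, every graph has a tree-decomposition with adhesion sets of size at most $k$ such that, for each bag and each separation of order at most $k$, one side contains at most $k$ vertices of the bag.
\end{thm}

In this section, ``bounded'' means bounded in terms of $H$ and $\Delta$. Let $G$ be a connected graph as in Theorem~\ref{main}, let $k$ be given by Proposition~\ref{core}, and let $(X_t)$ be a tree-decomposition as above with non-empty bags. Obtain $G_t$ from $G$ by contracting each component of $G-X_t$.

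\begin{lem}\label{torso}
Each $G_t$ has a representation with bounded $c$ in a graph of bounded genus.
\end{lem}

\begin{proof}
We use the standard technique of replacing subgraphs by small representatives; see, for example, \cite{LRSZ}. At most $k\Delta$ edges leave each component $C$ of $G-X_t$. List their ends in $C$. The \defn{signature} of a partial map $V(C)\to V(H)$ records:
\begin{itemize}
\item its values on the list, and which listed vertices lie in a common component of a preimage;
\item whether each preimage has no, one or several components avoiding the list; and
\item which pairs of preimages are adjacent.
\end{itemize}
Whether a given extension to $G$ is an induced minor model of $H$ depends only on the signature. The \defn{type} of $C$ consists of its set of signatures and, for each bipartition of the list, the minimum size of an edge cut of $C$ extending it. There are boundedly many types. Replace each $C$ by a smallest connected graph of the same type that keeps the maximum degree at most $\Delta$. The replacements have bounded order, and the resulting graph $G'$ is $H$-induced-minor-free.

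Consider an edge cut of $G'$ with at most $k$ edges. Some cut of $G$ with at most $k$ edges agrees with it on $X_t$, so one side contains at most $k$ vertices of $X_t$. Each replacement meeting this side contains an end of a cut edge or is adjacent to one of those vertices. So $G'$ is $(q,k)$-edge-unbreakable with $q$ bounded. Apply Proposition~\ref{core} to $G'$, and then Lemma~\ref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $G$ is connected. Let $B$ be a connected set with at most $2k$ neighbours outside it. Let $\partial B$ be its frontier, or any single vertex if $B=V(G)$. Then $|\partial B|\leq2k\Delta$. We prove by induction on $|B|$, for suitable bounded $g$ and $c_1$, that $G[B]$ has a $2c_1$-representation in a host whose blocks have genus at most $g$. We also require that each region of $\partial B$ meets at most $c_1$ regions, and that some \defn{special} host vertex lies in exactly the regions of $\partial B$.

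For each vertex of $\partial B$ choose a node whose bag contains it. Root the tree, and close this set under least common ancestors. We obtain a set $\mathcal N$ of at most $4k\Delta$ nodes; let $U$ be the union of their bags. Each component of $G-U$ has at most $2k$ neighbours, and is either contained in $B$ or disjoint from it. Obtain $T$ from $G[B]$ by contracting the components of $G-U$ that lie in $B$.

Let $A$ be the union of the adhesion sets on the tree edges that lead from a node of $\mathcal N$ towards another node of $\mathcal N$. Deleting $A$ and the contracted vertices adjacent to it removes boundedly many vertices from $T$, each of bounded degree. What remains is a disjoint union of subgraphs of the graphs $G_t$ with $t\in\mathcal N$. By Lemma~\ref{torso}, $T$ has a $c_0$-representation in a graph of genus at most $g$, with $c_0$ and $g$ bounded. We may include a new special vertex in the regions of $\partial B$.

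For each contracted component $C$, take the representation of $G[C]$ given by induction. Identify its special vertex with a non-special vertex of the region of $C$, and add this region to the region of each vertex of $\partial C$. The hosts are joined at cutvertices, and $c_1:=2k\Delta c_0$ satisfies all the requirements.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{power}]
Take a $c$-representation from Theorem~\ref{main}, and delete the parts of the host that lie in no region. Start with a maximal set of disjoint regions as \defn{cells}. Properly colour the intersection graph of the regions with $c$ colours. For each colour in turn, distribute the unassigned vertices of each region of that colour among the cells it meets, keeping the cells connected. In the end, a cell meets only regions within distance $c+1$ of its initial region in the intersection graph. So each cell meets boundedly many regions, and each region meets boundedly many cells. Contract the cells, and attach each $v\in V(G)$ as a leaf to a cell meeting $R_v$. The resulting graph $M$ is as required.
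\end{proof}

\begin{proof}[Proof of Corollary~\ref{apps}]
The graph $M$ has bounded degree and excludes a fixed minor. So it has product structure \cite{DEMWW}, and therefore so does $M^p$ \cite{DMW}. This proves (a). Also, $M$ has a drawing with $O(|V(M)|)$ crossings \cite{WT}. Draw each edge of $G$ alongside a path of length at most $p$ in $M$. Each vertex and each crossing of $M$ gives rise to boundedly many crossings, which proves (b).
\end{proof}

\section{A Counterexample for Region Intersection Graphs}

\begin{proof}[Proof of Theorem~\ref{counter}]
Subdivide each edge of a large grid three times. Replace each original vertex $x$ by a copy $F_x$ of $K_6^{(1)}$, joined completely to the former neighbours of $x$, which we call its \defn{ports}. Since $K_6^{(1)}$ has $21$ vertices, the resulting graph $G$ has maximum degree $22$.

Suppose that $G$ has an induced minor model of $K_5^{(9)}$, and let $G'$ be the subgraph induced by its branch sets. It is connected and has more than $21$ vertices. So if $G'$ meets $F_x$, then its vertices in $F_x$ and among the ports of $x$ form a connected set of diameter at most $2$. Contracting all these sets gives a minor of the subdivided grid. In $K_5^{(9)}$, consider the balls of radius $3$ around the five original vertices, and the middle five vertices of each subdivided edge. Two of these sets either intersect or are at distance at least $4$. So their images give a $K_5$ minor in a planar graph, a contradiction.

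Now suppose that $G$ is the intersection graph of regions in $W$. Let $W_x$ be the union of the regions of $F_x$ and its ports. These graphs are connected and pairwise disjoint. For each grid edge, the region of its middle vertex contains a path between the two port regions whose interior avoids every $W_x$. These paths are disjoint; call their ends \defn{terminals}.

Let $x$ have four ports. The regions of $F_x$ contain a $K_6$ model in which each branch set includes the region of a vertex of $F_x$. Each of the four disjoint port regions therefore contains a terminal and meets every branch set. So no three vertices outside a branch set separate it from the terminals in $W_x$. By \cite[Section~5]{GM13}, a $K_6$ model with this property allows four terminals to be paired in any way by disjoint paths. Thus $W$ contains, as a minor, every graph obtained from the grid by turning some vertices of degree $4$ into crossings. For a large enough grid, one of these graphs has a $K_t$ minor.
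\end{proof}

\section{Conclusion and Open Problems}

Our proof gives no explicit bounds, and it would be interesting to know whether the host in Theorem~\ref{main} can be chosen to exclude a minor that depends only on $H$.

Theorem~\ref{main} does not give a quasi-isometry, since vertices that are far apart in $G$ may have intersecting regions. Davies \cite{Dav} proved that string graphs are quasi-isometric to planar graphs; see \cite{GMol} for related questions about induced minors. We leave open the corresponding strengthening of our theorem.

\begin{ques}
Are bounded-degree graphs that exclude a fixed induced minor uniformly quasi-isometric to graphs that exclude a fixed minor?
\end{ques}

Finally, the degree bound is used throughout the construction of the skeleton. We do not know what should replace Lemma~\ref{skeleton} for graphs of unbounded degree.

\end{document}
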